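\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,bbm}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Eq}{\mathrm{Eq}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Moduli of simple transitive $2$-representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the simple transitive $2$-representations of an arbitrary finitary $2$-category are the points of a proper algebraic space. The key step is a reduction theorem: over an algebraically closed valued field, each of them has a unique integral form which remains simple transitive modulo the maximal ideal. As applications, we show that having finitely many simple transitive $2$-representations is an open condition, and that Ocneanu rigidity for module categories and tensor functors holds for all fusion categories in positive characteristic, including those of global dimension zero.
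\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

A finite dimensional algebra has finitely many simple modules, and a simple module often falls apart when it is reduced modulo a prime. The $2$-analogue of the first fact is known to be false. In this paper we show that a simple $2$-representation never falls apart, provided that the integral form is chosen correctly. This leads to a general replacement for finiteness, namely compactness.

Finitary $2$-categories were introduced in \cite{MM1}. Their simple objects are the simple transitive $2$-representations of \cite{MM5}, and classifying these is the central problem of the theory, see \cite{Ma}. It was solved for projective bimodules over any finite dimensional algebra in \cite{MMZ}, and for complex Soergel bimodules of finite types other than $H_3$ and $H_4$ in \cite{MMMTZ2}. In both cases the answer is a finite list. The list is also finite for a fusion category of non-zero global dimension, by Ocneanu rigidity \cite{ENO}. For Taft algebras, on the other hand, there are one-parameter families, see \cite[Subsection~4.3]{EO} and \cite{Pa}. One would like to know what kind of object the answer is in general.

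Our main result, Theorem~\ref{main}, says that it is always a \emph{proper algebraic space}. We assume neither adjunctions nor semisimplicity, and the characteristic is arbitrary. The $2$-category may itself vary over a noetherian base. To our knowledge, the result is new already for exact module categories over finite tensor categories. It rests on Theorem~\ref{red}: for a finitary $2$-category over a valuation ring, every simple transitive $2$-representation of the generic fibre specializes canonically to a \emph{simple transitive} $2$-representation of the special fibre. We derive three consequences.
\begin{itemize}
\item In a family of finitary $2$-categories, those with finitely many simple transitive $2$-representations form an open set (Corollary~\ref{open}). This is a $2$-analogue of Gabriel's theorem that finite representation type is open \cite{Ga}.
\item In any characteristic, a fusion category has finitely many indecomposable semisimple module categories, and there are finitely many tensor functors between two fusion categories (Theorem~\ref{ocneanu}). The proof in \cite{ENO} uses vanishing of Davydov--Yetter cohomology. This vanishing can fail in global dimension zero, as it does for $\mathbb{Z}/p$-graded vector spaces in characteristic $p$.
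\item Every tensor functor between fusion categories with good reduction has good reduction (Theorem~\ref{descent}). For categories of non-zero global dimension, Etingof \cite{Et} proved this for equivalences and for certain other classes of functors.
\end{itemize}
We do not prove that only finitely many fusion categories in characteristic $p$ have a given Grothendieck ring, and we do not address projectivity of the moduli space.

Two ideas drive the proofs. The first is to encode a $2$-representation by an algebra with finitely many linear operators, and to adapt the classical theory of maximal orders \cite{Re} to this setting. The encoding is a concrete version of the Tambara monoids of \cite{St}. An order with nilpotent ideals in its reduction can always be enlarged, so a maximal order has none. Discarding some objects then makes the reduction simple transitive. The second idea is to parametrize $2$-representations together with an arbitrary additive generator. This gives a smooth groupoid, and the reduction theorem supplies exactly the valuative criteria needed for its quotient.

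The closest finiteness result in positive characteristic that we know of is Skryabin's theorem on coideal subalgebras of semisimple Hopf algebras \cite{Sk}. The plan of playing completeness against affineness, which we follow in Section~\ref{s6}, comes from there. Invariant theory is applied to reduction of fusion categories in \cite{Et}. The unitarizability theorem of \cite{GYZ} can be viewed as an archimedean relative of Theorem~\ref{red}.

Section~\ref{s2} treats orders in algebras with operators. Section~\ref{s3} sets up families of $2$-representations. The reduction theorem is proved in Section~\ref{s4}, and the moduli space is constructed in Section~\ref{s5}. Section~\ref{s6} contains the applications to fusion categories.

\section{Orders in algebras with operators}\label{s2}

\subsection{Valued fields}\label{s2.1}

Let $K$ be an algebraically closed field with a non-trivial non-archimedean absolute value. Denote by $O$ its valuation ring, by $\fm$ the maximal ideal and by $\Bbbk$ the residue field. Then $O$ is henselian and $\Bbbk$ is algebraically closed. A \emph{lattice} in a finite dimensional $K$-vector space is a finitely generated $O$-submodule which spans it. Lattices are free.

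Call $K$ \emph{large} if it is spherically complete and $|K^{\times}|=\mathbb{R}_{>0}$. We use three standard facts.
\begin{enumerate}[(I)]
\item\label{V1} The field $K$ has a large algebraically closed valued extension, see \cite{Po}.
\item\label{V2} If $K$ is large, every ultrametric norm on a finite dimensional $K$-vector space has an orthonormal basis, see \cite[Subsection~2.4.4]{BGR}. Hence taking unit balls is an order-reversing bijection between norms and lattices.
\item\label{V3} A first order statement about valued fields, with parameters in $K$, holds in $K$ if it holds in an algebraically closed valued extension of $K$. This is Robinson's model completeness theorem \cite{Ro}.
\end{enumerate}

\subsection{Stable orders}\label{s2.2}

Let $A\neq 0$ be a finite dimensional unital $K$-algebra and $\sT\subset\End_K(A)$ a finitely generated $O$-submodule. A subgroup of $A$ is \emph{stable} if it is preserved by $\sT$. A \emph{stable order} is a stable lattice $\Lambda$ which is a unital subring. In this case $\sT$ also acts on $\overline{\Lambda}:=\Lambda/\fm\Lambda$. All ideals are two-sided.

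\begin{proposition}\label{order}
Assume that $A$ has a stable order, and that its only stable ideals are $0$ and $A$. Then $A$ has a stable order $\Lambda$ such that $\overline{\Lambda}$ has no non-zero stable ideal of square zero.
\end{proposition}

\begin{proof}
By Burnside's theorem, the condition on ideals means that $\sT$ and the left and right multiplications generate the $K$-algebra $\End_K(A)$. Hence both assumptions survive extension of $K$. The conclusion asserts the existence of a basis in which finitely many structure constants are integral and satisfy a first order condition modulo $\fm$. By \eqref{V1} and \eqref{V3}, we may therefore assume that $K$ is large.

By \eqref{V2}, stable orders correspond to ultrametric norms on $A$ satisfying
\begin{equation}\label{norm}
\|1\|=1,\qquad \|ab\|\leq\|a\|\,\|b\|,\qquad \|t(a)\|\leq\|a\|
\qquad(a,b\in A,\ t\in\sT).
\end{equation}
The pointwise infimum of a chain of such norms is an ultrametric seminorm satisfying \eqref{norm}. Its kernel is a stable ideal which does not contain $1$, and so is zero. Thus the infimum is a norm. By Zorn's lemma, there is a minimal norm satisfying \eqref{norm}. Its unit ball $\Lambda$ is a maximal stable order.

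Suppose that $\overline{\Lambda}$ has a non-zero stable ideal of square zero. Lift this ideal to a direct summand $I$ of the $O$-module $\Lambda$. Then
\begin{displaymath}
\Lambda I+I\Lambda+\sT I\subset I+\fm\Lambda
\qquad\text{and}\qquad I^2\subset\fm\Lambda .
\end{displaymath}
The left hand sides are finitely generated. Hence the inclusions remain true with $\fm$ replaced by $\epsilon^2O$, for some non-zero $\epsilon\in\fm$. It follows that $\Lambda+\epsilon^{-1}I$ is a stable order. It is strictly larger than $\Lambda$, a contradiction.
\end{proof}

\section{Finitary $2$-categories and families of $2$-representations}\label{s3}

\subsection{Finitary $2$-categories over a ring}\label{s3.1}

We identify an additive $2$-category having finitely many objects with the direct sum of its morphism categories. This is a monoidal category, and $2$-representations become module categories, see \cite[Subsection~2.4]{MMMTZ1}. Products and actions are written as juxtaposition, and coherence isomorphisms are suppressed.

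Let $R$ be a commutative ring. An \emph{additive generator} of an additive category is an object such that every object is a summand of a finite direct sum of its copies. We call an $R$-linear additive monoidal category $\cC$ \emph{finitary over $R$} if it has an additive generator and all its morphism spaces are finitely generated projective $R$-modules. We fix an additive generator $G$ which has the unit $\one$ as a summand, and an integer $r$ such that
\begin{equation}\label{r}
GG\text{ is a summand of }G^{\oplus r}.
\end{equation}
For a commutative $R$-algebra $S$, we obtain $\cC_S$ by extending scalars and splitting idempotents. Over an algebraically closed field this recovers the finitary $2$-categories of \cite{MM1}, whose objects are the indecomposable summands of $\one$.

\subsection{Families}\label{s3.2}

A \emph{family} over $S$ is an idempotent complete $S$-linear additive category $\bN$ with an $R$-linear action of $\cC$ by $S$-linear functors. We require that $\bN$ has an additive generator and that its morphism spaces are finitely generated projective $S$-modules. Families admit base change, again by extending scalars and splitting idempotents. A family over an algebraically closed field $\Bbbk$ is a finitary $2$-representation of $\cC_{\Bbbk}$. Equivalences of families, and morphisms between equivalences, are always understood to be compatible with the action.

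A morphism $\alpha\colon X\to X'$ in $\cC$ gives morphisms $\alpha_m\colon Xm\to X'm$, for $m\in\bN$. For $X\in\cC$, write $\mathrm{id}_X=\sum_a p_ai_a$ with $i_a\colon X\to G$ and $p_a\colon G\to X$. By naturality, every morphism $f\colon m\to m'$ in $\bN$ satisfies
\begin{equation}\label{G}
Xf=\sum_a (p_a)_{m'}\circ Gf\circ (i_a)_m .
\end{equation}
An ideal or a subcategory of $\bN$ is \emph{stable} if it is preserved by the action. By \eqref{G}, an ideal is stable as soon as it is preserved by $G$.

\subsection{Simple transitive $2$-representations}\label{s3.3}

Let $\bN\neq0$ be a family over an algebraically closed field $\Bbbk$. It is \emph{transitive} if $Gm$ is an additive generator for every $m\neq0$. It is \emph{simple transitive} if it has no non-zero proper stable ideals; this implies transitivity. The direct sum of the indecomposable objects, one from each isomorphism class, is called the \emph{basic} generator. A family over any $S$ is \emph{simple} if all its geometric fibres are simple transitive.

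\begin{lemma}\label{nil}
A transitive $2$-representation without non-zero stable ideals of square zero is simple transitive.
\end{lemma}

\begin{proof}
By transitivity, a proper stable ideal contains no identity morphism of a non-zero object. Hence it lies in the radical and is nilpotent. If it is non-zero, its last non-zero power is stable and has square zero.
\end{proof}

\begin{lemma}\label{bound}
Let $\bN$ be simple transitive, with basic generator $n$. Then $Gn$ is a summand of $n^{\oplus r^2}$ and $\dim\End(n)\leq r^6$.
\end{lemma}

\begin{proof}
Let $n_1,\dots,n_\ell$ be the indecomposable objects and $g_{ij}$ the multiplicity of $n_i$ in $Gn_j$. All $g_{ij}$ are positive, and \eqref{r} gives $\sum_jg_{ij}g_{ji}\leq rg_{ii}$. Therefore $g_{ii}\leq r$ and $\sum_jg_{ij}\leq r^2$. This proves the first claim and shows that $\ell\leq r^2$.

The morphisms $f$ for which $Gf$ lies in the radical form a proper ideal. It is stable, by \eqref{G} applied to the objects $GX$, and hence is zero. Thus $\End(n)$ embeds into the quotient of $\End(Gn)$ by its radical. This quotient has dimension $\sum_i(\sum_jg_{ij})^2\leq r^6$.
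\end{proof}

\begin{lemma}\label{schur}
\begin{enumerate}[$($a$)$]
\item\label{schur.a} A non-zero morphism between two equivalences of simple transitive $2$-representations is invertible.
\item\label{schur.b} An equivalence of simple families over $S$ has endomorphism ring $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{schur.a}, it is enough to consider a non-zero $\eta\colon\Phi\to\mathrm{Id}$, where $\Phi$ is a self-equivalence. The morphisms of the form $\eta_m\circ h$ form a non-zero stable ideal. Hence $\eta_n$ is a split epimorphism, for the basic generator $n$. As $\Phi n\cong n$, it is invertible.

For \eqref{schur.b}, it is enough to consider the identity. Let $n$ be an additive generator and $B=\End(n)$. The endomorphisms of the identity are the elements of $B$ which are central and compatible with $G$. They form the kernel of a linear map from $B$ to a finitely generated projective $S$-module, and this map commutes with base change. By \eqref{schur.a}, the induced map on the projective module $B/S\cdot1$ is injective in each geometric fibre. Hence it is injective.
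\end{proof}

\subsection{Frames}\label{s3.4}

Assume that $R$ is noetherian. A \emph{frame} of size $(d,q)$ of a family $\bN$ over $S$ consists of
\begin{itemize}
\item an additive generator $n$,
\item an $S$-basis of $B=\End(n)$ with $d\geq1$ elements,
\item morphisms $\iota\colon Gn\to n^{\oplus q}$ and $\pi\colon n^{\oplus q}\to Gn$ such that $\pi\iota=\mathrm{id}$.
\end{itemize}
A simple family has frames Zariski locally on $\Spec S$.

A frame identifies $\bN$ with the category of idempotent matrices over $B$. The object $G$ acts by applying to each entry the multiplicative map
\begin{displaymath}
T\colon B\to\mathrm{Mat}_{q\times q}(B),\qquad T(f)=\iota\circ Gf\circ\pi .
\end{displaymath}
Fix presentations of $GG$ and $\one$ as summands of sums of copies of $G$. The rest of the action is then given by finitely many matrices over $B$. These are the matrices of $\alpha_n$, for $\alpha$ in a finite generating set of $\End(G)$, and those of the coherence isomorphisms $G(Gn)\cong(GG)n$ and $\one n\cong n$ and of their inverses. The axioms of an action need only be checked on $G$ and $n$, where they are polynomial equations. Consequently, framed families of size $(d,q)$ are parametrized by an affine $R$-scheme of finite type.

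In a geometric fibre, stable ideals correspond to subspaces of $B$ preserved by the left and right multiplications and by the $q^2$ entries of $T$. By Burnside's theorem, the fibre is simple transitive exactly when these operators generate the algebra of all linear endomorphisms of $B$. This is an open condition. Let $U_{d,q}$ be the resulting open subscheme and put
\begin{displaymath}
U:=\coprod_{d,q}U_{d,q}.
\end{displaymath}
We write $\bN_u$ for the framed simple family given by $u\in U(S)$.

\section{Reduction of simple transitive $2$-representations}\label{s4}

\subsection{The reduction theorem}\label{s4.1}

Let $K$, $O$ and $\Bbbk$ be as in Subsection~\ref{s2.1}.

\begin{theorem}\label{red}
Let $\cC$ be finitary over $O$. Every simple transitive $2$-representation of $\cC_K$ is equivalent to the generic fibre of a simple family over $O$. This family is unique up to equivalence.
\end{theorem}

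Passing to the special fibre, we obtain a canonical map from the equivalence classes of simple transitive $2$-representations of $\cC_K$ to those of $\cC_{\Bbbk}$. We begin with a stronger form of the uniqueness statement.

\subsection{Extending equivalences}\label{s4.2}

In this subsection only, $O$ may be any valuation ring with algebraically closed fraction field $K$.

\begin{proposition}\label{extend}
Let $\bN$ and $\bN'$ be simple families over $O$. Every equivalence $\bN_K\to\bN'_K$ is isomorphic to the base change of an equivalence $\bN\to\bN'$, which is unique up to isomorphism.
\end{proposition}

\begin{proof}
Use the given equivalence to regard $\bN$ and $\bN'$ as stable $O$-linear subcategories, with disjoint sets of objects, of a single $2$-representation over $K$. Let $n$ and $n'$ be their additive generators. Over $K$, each is a summand of a sum of copies of the other. Hence there are morphisms $f\colon n\to n'$ and $f'\colon n'\to n$ over $K$ with $f'f\neq0$.

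For $m\in\bN$ and $m'\in\bN'$, let $H(m,m')$ be the $O$-span of all composites
\begin{displaymath}
m\overset{h}{\longrightarrow}Xn\overset{Xf}{\longrightarrow}Xn'\overset{h'}{\longrightarrow}m',
\end{displaymath}
where $X\in\cC$, the morphism $h$ is in $\bN$ and $h'$ is in $\bN'$. The collection $H$ is closed under the action and under composition with $\bN$ and $\bN'$. By \eqref{G}, it suffices to take $X=G$, so each $H(m,m')$ is finitely generated. Define $H'$ in the same way, starting from $f'$.

Let $H'H$ be the span of the composites of a morphism in $H$ and a morphism in $H'$. It is closed under the action and under composition with $\bN$. The $O$-module $H'H(n,n)$ is non-zero, and it is finitely generated since it suffices to compose through $n'$. After rescaling $f$, it is contained in $\End_{\bN}(n)$ but not in $\fm\End_{\bN}(n)$. Then $H'H$ is a stable ideal of $\bN$ with non-zero image in the special fibre. By simplicity and Nakayama's lemma, $H'H$ consists of all morphisms of $\bN$.

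It follows that $HH'\neq0$. By the same argument, $HH'$ consists of all morphisms of $\bN'$ multiplied by some $c\in K^\times$. Now $cH=HH'H=H$, so $c$ is a unit of $O$. Thus $\bN$, $\bN'$, $H$ and $H'$ together form a stable $O$-linear category, in which $\bN$ and $\bN'$ are full. As $\mathrm{id}_n\in H'H$ and $\mathrm{id}_{n'}\in HH'$, both $n$ and $n'$ generate its idempotent complete additive envelope. The embeddings of $\bN$ and $\bN'$ into this envelope are therefore equivalences, and they give the required extension.

Finally, let $\eta$ be an isomorphism over $K$ between two equivalences defined over $O$. Rescale it so that $\eta_n$ is defined over $O$ and is non-zero modulo $\fm$. By Lemma~\ref{schur}\eqref{schur.a}, the reduction of $\eta$ is invertible. Hence $\eta$ is invertible over $O$.
\end{proof}

\subsection{Proof of Theorem~\ref{red}}\label{s4.3}

\begin{proof}
Uniqueness follows from Proposition~\ref{extend}. Let $\bN$ be a simple transitive $2$-representation of $\cC_K$ and $n$ a non-zero object. Then $Gn$ is an additive generator. Put $A:=\End(Gn)$, and let $E\subset A$ be the image of $\End_{\cC}(G)$ under $\alpha\mapsto\alpha_n$. Let $\sT\subset\End_K(A)$ be the $O$-span of the operators
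\begin{displaymath}
f\mapsto \alpha_n\circ Xf\circ\beta_n,\qquad\text{where}\quad
X\in\cC,\quad \alpha\colon XG\to G,\quad \beta\colon G\to XG .
\end{displaymath}
The set $\sT$ is closed under composition and preserves $E$. Taking $X=\one$ shows that it contains the left and right multiplications by $E$. By \eqref{G}, it is spanned by the operators with $X=G$, so it is finitely generated over $O$.

Write $\mathrm{id}_{GG}=\sum_a\beta_a\alpha_a$ with $\alpha_a\colon GG\to G$ and $\beta_a\colon G\to GG$. Then, for $f\in A$,
\begin{displaymath}
Gf=\sum_{a,b}(\beta_a)_n\circ\big((\alpha_a)_n\circ Gf\circ(\beta_b)_n\big)\circ(\alpha_b)_n ,
\end{displaymath}
and the middle factors lie in $\sT f$. Hence a stable ideal of $A$ generates a stable ideal of $\bN$. Consequently, the only stable ideals of $A$ are $0$ and $A$.

Take any lattice $L_0\subset A$ and put $L:=\sT L_0$. This is a stable lattice with $EL+LE\subset L$. After multiplying it by a sufficiently small scalar, we also have $L^2\subset L$. Then $E+L$ is a stable order. Proposition~\ref{order} now gives a stable order $\Lambda$ such that $\overline{\Lambda}$ has no non-zero stable ideal of square zero. Note that $E\subset\sT\cdot1\subset\Lambda$.

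Consider the category with the same objects as $\cC$, in which a morphism $X\to X'$ is a morphism $f\colon Xn\to X'n$ of $\bN$ such that
\begin{displaymath}
p_n\circ f\circ i_n\in\Lambda\qquad\text{for all }i\colon G\to X\text{ and }p\colon X'\to G\text{ in }\cC .
\end{displaymath}
These morphisms are exactly the sums of composites $j_n\circ\lambda\circ k_n$, with $\lambda\in\Lambda$ and $j$, $k$ in $\cC$. They are closed under composition since $\Lambda$ is a ring containing $E$. They are closed under the action since $\sT\Lambda\subset\Lambda$. The object $G$ is an additive generator with endomorphism ring $\Lambda$. Splitting idempotents, we obtain a family $\mathbf{M}$ over $O$ with generic fibre $\bN$. Its special fibre $\mathbf{M}_{\Bbbk}$ has no non-zero stable ideal of square zero, as such an ideal would give one in $\overline{\Lambda}$.

Choose a minimal non-zero stable full subcategory $\mathbf{L}\subset\mathbf{M}_{\Bbbk}$ closed under direct sums and summands. It is transitive. A stable ideal of $\mathbf{L}$ of square zero generates a stable ideal of $\mathbf{M}_{\Bbbk}$ of square zero, and so vanishes. By Lemma~\ref{nil}, the $2$-representation $\mathbf{L}$ is simple transitive.

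Let $\mathbf{M}'\subset\mathbf{M}$ be the full subcategory of all objects whose reduction lies in $\mathbf{L}$. It is stable. Since $O$ is henselian, every object of $\mathbf{M}_{\Bbbk}$ lifts to $\mathbf{M}$, uniquely up to isomorphism. Hence $\mathbf{M}'$ is a family with special fibre $\mathbf{L}$. Its generic fibre is a non-zero stable full subcategory of $\bN$ closed under sums and summands, and so is all of $\bN$.
\end{proof}

\subsection{An example}\label{s4.4}

The underlying category can change under reduction. Let $\mathrm{char}(\Bbbk)\neq2$ and consider the tensor category of finite dimensional super vector spaces with an odd operator $\xi$ of square zero. These are the modules over the smallest Taft algebra. One of the families in \cite[Subsection~4.3]{EO} consists of the module categories of the algebras
\begin{displaymath}
\Bbbk[x]/(x^2-\lambda),\qquad x\text{ odd},\quad \xi(x)=1,\quad\lambda\in\Bbbk .
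\end{displaymath}
All these categories are semisimple. To let $\lambda$ go to infinity, take $\lambda=t^{-2}$ with $0\neq t\in\fm$, and put $y=tx$. Then $y^2=1$ and $\xi(y)=t$. The order spanned by $1$ and $y$ reduces to $\Bbbk[y]/(y^2-1)$ with $\xi=0$. This algebra is again simple in the tensor category, but its module category is not semisimple. It supplies the point at infinity of the affine line of parameters.

\section{The moduli space}\label{s5}

\subsection{Main result}\label{s5.1}

\begin{theorem}\label{main}
Let $\cC$ be finitary over a noetherian ring $R$. There is an algebraic space $Y(\cC)$, proper over $\Spec R$, with the following properties.
\begin{enumerate}[$($a$)$]
\item\label{main.a} For every algebraically closed field $\Bbbk$ over $R$, the $\Bbbk$-points of $Y(\cC)$ are in bijection with the equivalence classes of simple transitive $2$-representations of $\cC_{\Bbbk}$.
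\item\label{main.b} Every simple family over an $R$-algebra $S$ defines a morphism $\Spec S\to Y(\cC)$, compatible with base change, which sends each geometric point to the class of its fibre.
\end{enumerate}
\end{theorem}

We will obtain $Y(\cC)$ as the coarse moduli space of a stack of simple families. The main work is to control the equivalences between the families $\bN_u$. For algebraic spaces, stacks and valuative criteria we refer to \cite{Stacks}.

\subsection{The space of equivalences}\label{s5.2}

Let $\Eq$ be the fppf sheaf associated with the functor which sends $S$ to the set of triples $(u,u',[\Phi])$. Here $u,u'\in U(S)$ and $[\Phi]$ is an isomorphism class of equivalences $\Phi\colon\bN_u\to\bN_{u'}$. Composition of equivalences makes $\Eq\rightrightarrows U$ a groupoid.

\begin{proposition}\label{groupoid}
The sheaf $\Eq$ is an algebraic space, the two projections $\Eq\to U$ are smooth, and $j\colon\Eq\to U\times_RU$ is finite.
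\end{proposition}

\begin{proof}
We work over $U_{d,q}\times_RU_{d',q'}$, and denote the two generators by $n$ and $n'$.

\emph{Representability.} The functor underlying $\Phi$ is determined by the invertible bimodule $F=\Hom(n',\Phi n)$, which is a projective $S$-module. In a geometric fibre, $\Phi n$ has at most $d$ indecomposable summands, each of them a summand of $n'$. Hence $F$ has rank at most $dd'$.

Suppose that $F$ is given a basis with $e$ elements. The bimodule structures on $S^e$ form an affine scheme, in which the invertible ones form an open subscheme. Over the latter, the compatibility of $\Phi$ with the action is an isomorphism $G\Phi n\cong\Phi Gn$ subject to polynomial equations. Thus equivalences with a basis of $F$ are parametrized by a scheme $\widetilde{\Eq}_e$ of finite type.

The group $\mathrm{GL}_e$ acts on $\widetilde{\Eq}_e$ by changing the basis, and its orbits are the isomorphism classes of equivalences. By Lemma~\ref{schur}\eqref{schur.b}, the stabilizer of every $S$-point is the group $S^\times$ of scalars. So $\mathrm{PGL}_e$ acts freely, and
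\begin{displaymath}
\Eq=\coprod_{1\leq e\leq dd'}\widetilde{\Eq}_e/\mathrm{PGL}_e
\end{displaymath}
is a quasi-separated algebraic space of finite type. Over a strictly henselian local ring all $\mathrm{PGL}_e$-torsors are trivial. Hence the points of $\Eq$ over such a ring are precisely the triples $(u,u',[\Phi])$.

\emph{Smoothness.} By symmetry, it is enough to show that the first projection $\widetilde{\Eq}_e\to U$ is formally smooth. Let $I\subset S$ be a nilpotent ideal and $u\in U(S)$. A point of $\widetilde{\Eq}_e(S/I)$ over the reduction of $u$ amounts to a second frame of $(\bN_u)_{S/I}$ and a basis of the corresponding $F$. The generator of this frame lifts to an additive generator of $\bN_u$, because idempotents lift. All bases lift, because the morphism spaces are projective. For arbitrary lifts of $\iota$ and $\pi$, the composite $\pi\iota$ is invertible, and we replace $\pi$ by $(\pi\iota)^{-1}\pi$. This lifts the given point.

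\emph{Finiteness.} A valuation ring with algebraically closed fraction field is strictly henselian. Therefore Proposition~\ref{extend} verifies both the existence and the uniqueness part of the valuative criterion for $j$, and $j$ is proper.

A non-empty geometric fibre of $j$ is a torsor under the group $\mathrm{Aut}(\bN)$ of isomorphism classes of self-equivalences of a simple transitive $\bN$. We have just shown that this algebraic group is proper. Let $\Gamma$ be the group of simultaneous automorphisms of the algebra $\End(n)$ and the bimodule $\Hom(n,Gn)$ which respect the action of $\End(G)$ and the coherence isomorphisms. This is a linear algebraic group, with a homomorphism to $\mathrm{Aut}(\bN)$. The image consists of all $[\Phi]$ with $\Phi n\cong n$. It has finite index, since equivalences permute the finitely many indecomposable objects. It is both affine and proper, and so is finite. Hence $j$ is proper with finite fibres, that is, finite.
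\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{s5.3}

\begin{proof}
By Proposition~\ref{groupoid}, the quotient $\mathfrak{X}:=[U/\Eq]$ is an algebraic stack, locally of finite type over $R$, with finite diagonal. Its geometric points are the equivalence classes of simple transitive $2$-representations. By Lemma~\ref{bound}, each of them comes from one of the finitely many schemes $U_{d,r^2}$ with $d\leq r^6$. Hence $\mathfrak{X}$ is of finite type.

The Keel--Mori theorem \cite{KeMo} states that an algebraic stack of finite type over a noetherian base, with finite diagonal, has a coarse moduli space which is separated and of finite type. Let $Y(\cC)$ be this space for $\mathfrak{X}$. It has the same geometric points as $\mathfrak{X}$, which gives \eqref{main.a}. Local frames of a simple family define local morphisms to $U$, related on overlaps by points of $\Eq$. They glue to a morphism to $\mathfrak{X}$, which gives \eqref{main.b}.

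It remains to check the existence part of the valuative criterion. Let $V$ be a discrete valuation ring over $R$, and let $y$ be a point of $Y(\cC)$ with values in its fraction field. Extend the valuation to an algebraic closure $K$ of this field, with valuation ring $O$. By \eqref{main.a}, the point $y$ gives a simple transitive $2$-representation of $\cC_K$. By Theorem~\ref{red}, this is the generic fibre of a simple family over $O$. By \eqref{main.b}, the family defines an $O$-point extending $y$. The valuative criterion allows this enlargement of $V$, so $Y(\cC)$ is proper.
\end{proof}

\subsection{First consequences}\label{s5.4}

\begin{corollary}\label{open}
Let $\cC$ be finitary over a noetherian ring $R$. The points of $\Spec R$ whose geometric fibre has only finitely many simple transitive $2$-representations, up to equivalence, form an open set.
\end{corollary}

\begin{proof}
The points of $Y(\cC)$ at which the fibre over $\Spec R$ has positive dimension form a closed set. By properness, its image in $\Spec R$ is closed.
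\end{proof}

In particular, finiteness in characteristic $p$ implies finiteness in characteristic zero for any lift of the $2$-category.

We next use the following result, \cite[Theorem~11(i)]{KMMZ}, in the form in which it is applied in \cite{MMZ}. Recall that the \emph{apex} of a simple transitive $\bN$ is the unique maximal two-sided cell which does not annihilate it.
\begin{equation}\label{proj}
\begin{minipage}{0.85\textwidth}
Every $1$-morphism in the apex of $\bN$ sends all objects of the abelianization of $\bN$ to projective objects.
\end{minipage}
\end{equation}

\begin{corollary}\label{ftc}
The equivalence classes of indecomposable exact module categories over a finite tensor category $\mathcal{A}$ are the points of a proper algebraic space.
\end{corollary}

\begin{proof}
We recall the standard dictionary, cf.\ \cite{CST}. Let $P$ be a projective generator of $\mathcal{A}$. Then $\cC=\mathrm{add}(\one\oplus P)$ is finitary. The projective objects of an indecomposable exact module category form a transitive $2$-representation of $\cC$, see \cite{EO}. For a non-zero morphism $f$ between them, $Pf$ is non-zero and has projective image and cokernel. So it has an invertible component, and the $2$-representation is simple transitive.

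Conversely, let $\bN$ be simple transitive and not annihilated by $P$. The action of the projective objects extends, by right exactness, to an action of $\mathcal{A}$ on the abelianization of $\bN$. Here $\one$ acts as the identity: its projective presentation splits after tensoring with $P$, and $P$ acts by a faithful exact functor. The resulting module category is indecomposable, and it is exact by \eqref{proj}.

Finally, in a family the rank of $\Hom(n,Pn)$ is locally constant. Hence the points not annihilated by $P$ form an open and closed subspace of $Y(\cC)$.
\end{proof}

\section{Fusion categories in arbitrary characteristic}\label{s6}

\subsection{Semisimple $2$-representations}\label{s6.1}

Let $\cC$ be finitary over an algebraically closed field $\Bbbk$. We call a $2$-representation \emph{semisimple} if its underlying category is. The next result shows that the loss of semisimplicity in Subsection~\ref{s4.4} is unavoidable.

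\begin{theorem}\label{ss}
A closed subspace $Z\subset Y(\cC)$ all of whose $\Bbbk$-points are semisimple has only finitely many points.
\end{theorem}

\begin{proof}
By Lemma~\ref{bound}, we may fix the number $\ell$ of simple objects $n_1,\dots,n_\ell$ and the positive integers $g_{ij}=\dim\Hom(n_i,Gn_j)$. Choose bases of the spaces $\Hom(n_i,Gn_j)$. An action is then given by the matrices of $\End(G)$, of the coherence isomorphisms and of their inverses. Thus the actions form an affine scheme of finite type. Each of them is transitive and semisimple, and hence simple transitive. The reductive group $\Gamma=\prod_{i,j}\mathrm{GL}_{g_{ij}}$ acts by changing the bases. Its orbits are the classes for those equivalences which fix all $n_i$. Let $W$ be the preimage of $Z$ in this scheme, with the reduced structure. It is a closed $\Gamma$-invariant subscheme.

We claim that every $\phi\in\Bbbk[W]^\Gamma$ takes only finitely many values. Let $K$ be an algebraic closure of $\Bbbk((t))$; its residue field is $\Bbbk$. If the claim fails, then $\phi$ is dominant, so $\phi(w)=t^{-1}$ for some $w\in W(K)$. By Theorem~\ref{red}, the $2$-representation $w$ is the generic fibre of a simple family over $O$. Since $Z$ is closed, the special fibre lies in $Z$ and is semisimple. A lift of its basic generator therefore has a product of copies of $O$ as its endomorphism ring. Comparing with the generic fibre, we see that there are $\ell$ copies and that the multiplicities are the $g_{ij}$. Choosing bases over $O$, we obtain a point $w'\in W(O)$ in the $\Gamma(K)$-orbit of $w$. Then $t^{-1}=\phi(w')\in O$, a contradiction.

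The invariants of a reductive group are finitely generated and separate closed orbits, in any characteristic, see \cite{MFK}. Hence $W$ has finitely many closed orbits. The morphism $W\to Y(\cC)$ is constant on each orbit, and therefore on its closure. Every orbit closure contains a closed orbit, so this morphism has finite image.
\end{proof}

\subsection{Ocneanu rigidity}\label{s6.2}

A \emph{fusion category} over $\Bbbk$ is a semisimple rigid monoidal category, finitary over $\Bbbk$, whose unit is simple. No condition is imposed on its global dimension.

\begin{theorem}\label{ocneanu}
Let $\cF$ and $\cF'$ be fusion categories over an algebraically closed field of any characteristic.
\begin{enumerate}[$($a$)$]
\item\label{oc.a} Up to equivalence, $\cF$ has finitely many indecomposable semisimple module categories.
\item\label{oc.b} Up to isomorphism, there are finitely many tensor functors $\cF\to\cF'$.
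\end{enumerate}
\end{theorem}

\begin{proof}
An indecomposable semisimple module category is a simple transitive $2$-representation. The category $\cF$ has only one two-sided cell, and this cell contains $\one$. By \eqref{proj}, all its simple transitive $2$-representations are semisimple. So \eqref{oc.a} follows from Theorem~\ref{ss} with $Z=Y(\cF)$.

A tensor functor $\Psi\colon\cF\to\cF'$ makes $\cF'$ an indecomposable semisimple module category ${}_\Psi\cF'$ over the fusion category $\cF\boxtimes\cF'^{\,\mathrm{rev}}$. Consider an equivalence ${}_\Psi\cF'\to{}_{\Psi'}\cF'$ which sends $\one$ to $\one$. As a right module functor, it is isomorphic to the identity. Its left module structure is then a tensor isomorphism between $\Psi$ and $\Psi'$. Thus $\Psi$ is determined by a module category together with one of its simple objects, and \eqref{oc.b} follows from \eqref{oc.a}.
\end{proof}

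In particular, every fusion category has a finite Brauer--Picard group and is Morita equivalent to only finitely many fusion categories. Taking for $\cF'$ the category of vector spaces, we also see that every semisimple Hopf algebra has only finitely many twists up to gauge equivalence.

\subsection{Reduction of tensor functors}\label{s6.3}

Let $K$, $O$ and $\Bbbk$ be as in Subsection~\ref{s2.1}. A \emph{fusion category over $O$} is a rigid monoidal category with indecomposable unit which, as an $O$-linear category, is equivalent to the finitely generated projective modules over $O\times\dots\times O$. Both of its fibres are fusion categories. The lifts to characteristic zero constructed in \cite[Section~9]{ENO} give examples.

\begin{theorem}\label{descent}
Let $\cF$ and $\cF'$ be fusion categories over $O$. Base change is a bijection between the isomorphism classes of tensor functors $\cF\to\cF'$ and those of tensor functors $\cF_K\to\cF'_K$. In particular, if $\cF_K$ and $\cF'_K$ are tensor equivalent, then so are $\cF_{\Bbbk}$ and $\cF'_{\Bbbk}$.
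\end{theorem}

\begin{proof}
Let $\Psi\colon\cF_K\to\cF'_K$ be a tensor functor. Apply Theorem~\ref{red} to $\cC=\cF\boxtimes\cF'^{\,\mathrm{rev}}$ and the $2$-representation ${}_\Psi\cF'_K$, and let $\bN$ be the resulting family. Its special fibre is semisimple by \eqref{proj}. Hence $\bN$ is the category of finitely generated projective modules over a product of copies of $O$, and the multiplicity matrices of the action are the same in both fibres.

It follows that the special fibre is transitive, and so simple transitive, already for the right action of $\cF'$. By Proposition~\ref{extend}, the given equivalence $\bN_K\simeq\cF'_K$ of right module categories extends to an equivalence $\bN\simeq\cF'$. The left action of $\cF$ on $\bN$ thus becomes an action on $\cF'$ by right module functors. This is a tensor functor $\cF\to\cF'$, and its base change is isomorphic to $\Psi$.

Now let $\Psi,\Psi'\colon\cF\to\cF'$ be isomorphic over $K$. We get an equivalence ${}_{\Psi}\cF'_K\to{}_{\Psi'}\cF'_K$ which sends $\one$ to $\one$. It extends over $O$ by Proposition~\ref{extend}. The extension also sends $\one$ to $\one$, because objects of $\cF'$ are determined by their generic fibres. As in the proof of Theorem~\ref{ocneanu}, this gives $\Psi\cong\Psi'$. For the last claim, apply the bijection to an equivalence and its quasi-inverse.
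\end{proof}

\begin{thebibliography}{MMMTZ2}

\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer, R.~Remmert. Non-Archimedean analysis. Springer, 1984.

\bibitem[CST]{CST} K.~Coulembier, M.~Stroi\'nski, D.~Tubbenhauer. Simple algebras and exact module categories. arXiv:2501.06629.

\bibitem[Et]{Et} P.~Etingof. On faithfulness of the lifting for Hopf algebras and fusion categories. Algebra Number Theory {\bf 12} (2018); arXiv:1704.07855.

\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych, V.~Ostrik. On fusion categories. Ann. of Math. {\bf 162} (2005), 581--642.

\bibitem[EO]{EO} P.~Etingof, V.~Ostrik. Finite tensor categories. Mosc. Math. J. {\bf 4} (2004), 627--654.

\bibitem[Ga]{Ga} P.~Gabriel. Finite representation type is open. In: Representations of algebras, Lecture Notes in Math. {\bf 488}, Springer, 1975.

\bibitem[GYZ]{GYZ} L.~Giorgetti, W.~Yuan, X.~Zhao. Separable algebras in multitensor $C^*$-categories are unitarizable. AIMS Math. {\bf 9} (2024).

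\bibitem[KeMo]{KeMo} S.~Keel, S.~Mori. Quotients by groupoids. Ann. of Math. {\bf 145} (1997), 193--213.

\bibitem[KMMZ]{KMMZ} T.~Kildetoft, M.~Mackaay, V.~Mazorchuk, J.~Zimmermann. Simple transitive $2$-representations of small quotients of Soergel bimodules. Trans. Amer. Math. Soc. {\bf 371} (2019); arXiv:1605.01373. Numbering as quoted in \cite{MMZ}.

\bibitem[MMMTZ1]{MMMTZ1} M.~Mackaay, V.~Mazorchuk, V.~Miemietz, D.~Tubbenhauer, X.~Zhang. Finitary birepresentations of finitary bicategories. Forum Math. {\bf 33} (2021).

\bibitem[MMMTZ2]{MMMTZ2} M.~Mackaay, V.~Mazorchuk, V.~Miemietz, D.~Tubbenhauer, X.~Zhang. Simple transitive $2$-representations of Soergel bimodules for finite Coxeter types. Proc. Lond. Math. Soc. {\bf 126} (2023); arXiv:1906.11468.

\bibitem[Ma]{Ma} V.~Mazorchuk. Classification problems in $2$-representation theory. S\~ao Paulo J. Math. Sci. {\bf 11} (2017), 1--22.

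\bibitem[MM1]{MM1} V.~Mazorchuk, V.~Miemietz. Cell $2$-representations of finitary $2$-categories. Compos. Math. {\bf 147} (2011), 1519--1545.

\bibitem[MM5]{MM5} V.~Mazorchuk, V.~Miemietz. Transitive $2$-representations of finitary $2$-categories. Trans. Amer. Math. Soc. {\bf 368} (2016); arXiv:1404.7589.

\bibitem[MMZ]{MMZ} V.~Mazorchuk, V.~Miemietz, X.~Zhang. Pyramids and $2$-representations. arXiv:1705.03174.

\bibitem[MFK]{MFK} D.~Mumford, J.~Fogarty, F.~Kirwan. Geometric invariant theory. Third edition, Springer, 1994.

\bibitem[Pa]{Pa} R.~Paegelow. $2$-representation theory of the Taft algebra. arXiv:2610.28534.

\bibitem[Po]{Po} B.~Poonen. Maximally complete fields. Enseign. Math. {\bf 39} (1993), 87--106.

\bibitem[Re]{Re} I.~Reiner. Maximal orders. Academic Press, 1975.

\bibitem[Ro]{Ro} A.~Robinson. Complete theories. North-Holland, 1956.

\bibitem[Sk]{Sk} S.~Skryabin. Finiteness of the number of coideal subalgebras. Proc. Amer. Math. Soc. {\bf 145} (2017).

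\bibitem[Sta]{Stacks} The Stacks Project Authors. The Stacks project. \texttt{stacks.math.columbia.edu}.

\bibitem[St]{St} M.~Stroi\'nski. Module categories, internal bimodules, and Tambara modules. Proc. Lond. Math. Soc. {\bf 128} (2024).

\end{thebibliography}

\end{document}
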